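# The free energy of polyanalytic ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polyanalytic ensemble is the determinantal process of $qn$ points in the plane built from the functions $\bar z^rz^j$, $r<q$, $j<n$, and a weight $e^{-nQ}$. For $q=1$ it is the determinantal Coulomb gas. The free energy expansion of that gas, with a logarithmic term fixed by the topology of the droplet, was recently proved by Byun, Hedenmalm, Wennman and Yoo. We find the expansion with error $o(1)$ for every $q$, for real-analytic potentials whose droplet is an analytic Jordan domain. For $q\ge2$ it contains a new term, an explicit Fredholm determinant governed by the Hankel matrix of the exterior conformal map $\psi$. If $\psi$ is rational of degree $d+1$, the coefficient of $\log n$ is shifted by $\binom{q+1}{3}d$. Otherwise the new term grows faster than $\log n$, and it can be of order $\log^2n$. The proof uses a Szegő–Widom theorem for matrix weights in the plane, which we also establish.

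## 1. The free energy problem for polyanalytic ensembles

### 1.1. Notation

Let $\mathbb T$ be the unit circle, $d\sigma$ its normalized length measure, and $\mathbb D_e=\{|\zeta|>1\}$. We put $dA=\pi^{-1}dx\,dy$ and $\Delta=\partial\bar\partial$. The space of polynomials of degree less than $k$ is $\mathrm{Pol}_k$.

The large parameter is the integer $n$, and $\hbar=1/n$. Constants $c,C>0$ do not depend on $n$. A quantity is *negligible* if its norm is $O(n^{-N})$ for every $N$, and $x\equiv y$ means that $x-y$ is negligible. We abbreviate $O(a\log^Cn)$ to $\tilde O(a)$.

The integer $q\ge1$ is fixed, and $q\times q$ matrices are indexed by $0,\dots,q-1$. A matrix is *unipotent* if it is upper triangular with ones on the diagonal. Scalar operators act on vectors componentwise. The trace norm and Hilbert–Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_2$.

### 1.2. The potential and the partition function

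Let $Q:\mathbb C\to\mathbb R$ be of class $C^2$, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$, and put
$$\langle f,g\rangle=\int_{\mathbb C}f\bar g\,e^{-nQ}dA,\qquad\|f\|^2=\langle f,f\rangle .$$
The orthogonal projection onto $\mathrm{Pol}_n$ is denoted by $P$.

The *polyanalytic ensemble* [HH], [Ha] is the determinantal process associated with the span of the functions $\bar z^rz^j$, $0\le r<q$, $0\le j<n$. When $\Delta Q$ is constant, it describes free fermions with $n$ particles for each of the first $q$ Landau levels. Its partition function is
$$Z_{n,q}=\frac1{(qn)!}\int_{\mathbb C^{qn}}\big|\det(\bar z_i^{\,r}z_i^j)\big|^2\prod_ie^{-nQ(z_i)}dA(z_i)=\det\big(\langle\bar z^rz^j,\bar z^sz^k\rangle\big).$$
The problem is to find the asymptotics of the free energy $\log Z_{n,q}$.

### 1.3. Further assumptions, and the case $q=1$

Let $\check Q$ be the largest subharmonic minorant of $Q$ that grows like $\log|z|^2+O(1)$. It is of class $C^{1,1}$ and is harmonic off the *droplet* $S=\{Q=\check Q\}$. Throughout, we assume:

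(i) $S$ is the closed region bounded by a real-analytic Jordan curve $\Gamma$;

(ii) $Q$ is real-analytic and $\rho:=\Delta Q>0$ in a neighborhood of $S$.

The equilibrium measure is $\mu=1_S\rho\,dA$. We write $\mu(g)=\int g\,d\mu$ and $\ell=\log\rho$. Let
$$\psi(\zeta)=\psi_{-1}\zeta+\psi_0+\psi_1\zeta^{-1}+\psi_2\zeta^{-2}+\cdots,\qquad\psi_{-1}>0,$$
map $\mathbb D_e$ conformally onto $\mathbb C\setminus S$, and let $\phi=\psi^{-1}$. We identify functions near $\Gamma$ with functions near $\mathbb T$ by $z=\psi(\zeta)$. In particular, $\ell_k$ denotes the $k$th Fourier coefficient of $\ell\circ\psi$.

For $q=1$, the logarithmic term in the free energy was predicted by Jancovici, Manificat and Pisani [JMP], and the constant term by Zabrodin and Wiegmann [ZW]. Both predictions are proved in [BHWY, Theorem 1.1]. In our normalization that theorem reads
$$\log Z_{n,1}=-\mathcal I_Qn^2-\tfrac12n\log n+\tfrac12\big(\log2\pi-\mu(\ell)\big)n-\tfrac1{12}\log n+\mathcal F_Q+O(n^{-1}).\tag{1.3.1}$$
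Here $\mathcal I_Q$ is the weighted logarithmic energy of $\mu$, and $\mathcal F_Q$ is an explicit constant. The coefficient $-\frac1{12}$ depends only on the Euler characteristic of $S$. For $q\ge2$ and general $Q$, no expansion of this precision appears to be known.

### 1.4. Approach to the problem

The ratio $Z_{n,q}/Z_{n,1}^q$ is the determinant of the compression to $\mathrm{Pol}_n^q$ of the matrix function $(z^r\bar z^s)_{r,s}$. This matrix has rank one at every point, so a theorem of Szegő type does not apply to it. In the Berezin–Toeplitz algebra, however, it has a factorization $L^*DL$, with $L$ unipotent and $D$ diagonal and invertible. The factor $D$ can be treated by a Szegő theorem.

The factor $L$ contributes only because it fails to preserve $\mathrm{Pol}_n^q$. We show that this failure is confined to $O(\log^2n)$ states concentrated along $\Gamma$. Let $\mathcal S$ be the Schwarz function, the holomorphic function near $\Gamma$ that equals $\bar z$ on $\Gamma$. The norm of an edge state is naturally expressed through the coefficients of the powers of $\sqrt n(\bar z-\mathcal S)$, whereas the degree restriction is imposed on the coefficients of the powers of $\bar z$. The change of basis between the two produces the new term.

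### 1.5. The shape of the edge term

Let $H_-\subset L^2(\mathbb T,d\sigma;\mathbb C^q)$ consist of the functions with strictly negative frequencies, and let $\mathsf P$ be the orthogonal projection onto it. For a matrix function $\Lambda$ on $\mathbb T$, define operators on $H_-$ by
$$\mathsf T(\Lambda)x=\mathsf P\Lambda x,\qquad\mathsf H(\Lambda)x=(1-\mathsf P)\Lambda x.$$
If $\Lambda$ is real-analytic and unipotent, then $\mathsf T(\Lambda)$ is invertible, and $\Lambda H_-$ is the graph of the trace class operator $Y=\mathsf H(\Lambda)\mathsf T(\Lambda)^{-1}$. We put
$$\mathcal A(\Lambda)=\det(1+Y^*Y)\ge1.$$

Let $\gamma$ be the zero-free holomorphic function near $\overline{\mathbb D}_e\cup\{\infty\}$ with $|\gamma|^2=\rho$ on $\mathbb T$ and $\gamma(\infty)>0$. Let $\mathcal N$ be the $q\times q$ matrix whose only nonzero entries are $\mathcal N_{r-1,r}=\sqrt r$. The symbol that governs the edge is
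$$\Lambda_n=\exp\bigg(\sqrt n\,\gamma\bar\psi\,\mathcal N+\frac12\,\frac{\gamma\,\overline{\zeta\psi'}}{\bar\gamma\,\zeta\psi'}\,\mathcal N^2\bigg)\quad\text{on }\mathbb T.\tag{1.5.1}$$

### 1.6. Main results

**Theorem 1.6.1.** *Under* (i)–(ii), *as $n\to\infty$,*
$$\log Z_{n,q}=q\log Z_{n,1}-\binom q2n\big(\log n+\mu(\ell)\big)+n\sum_{r<q}\log r!+\log\mathcal A(\Lambda_n)+\binom{q+1}3\mathcal C_Q+o(1),$$
*where*
$$\mathcal C_Q=\frac12\int_S\big(|\partial\ell|^2-\Delta\ell\big)dA+\sum_{k\ge1}k|\ell_k|^2.$$

Together with (1.3.1), this gives the free energy up to $o(1)$. The size of the edge term is described by the Hankel matrix $\mathsf H_\psi=(\psi_{j+k+1})_{j,k\ge0}$.

**Theorem 1.6.2.** *Let $q\ge2$. Then*
$$\log\mathcal A(\Lambda_n)=\binom{q+1}3\log\det(1+n\mathsf H_\psi^*\mathsf H_\psi)+O(\log n)=O(\log^2n).$$

(a) *If $\psi$ is rational of degree $d+1$, then $\log\mathcal A(\Lambda_n)-\binom{q+1}3d\log n$ has a finite limit.*

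(b) *If $\psi$ is not rational, then $\log\mathcal A(\Lambda_n)/\log n\to\infty$.*

(c) *There are potentials satisfying* (i)–(ii), *with $\Delta Q$ constant near $S$, for which $\log\mathcal A(\Lambda_n)\ge c\log^2n$ for large $n$.*

Thus for $q\ge2$, the free energy has an expansion in $n^2$, $n\log n$, $n$, $\log n$ and $1$ if and only if $\psi$ is rational. The coefficient of $\log n$ is then
$$-\frac q{12}+\binom{q+1}3(\deg\psi-1).$$
It takes the topological value $-q/12$ only when $S$ is a disk.

For the third result, let $g^S$ denote the function that equals $g$ on $S$ and is the bounded harmonic extension of $g|_\Gamma$ outside. Put
$$\nu(g)=\frac12\int_S\Delta g\,dA-\frac12\int_{\mathbb C}\partial g^S\,\bar\partial\ell^S\,dA.$$

**Theorem 1.6.3.** *Let $f,g$ be bounded smooth complex $q\times q$ matrix functions on $\mathbb C$, and let $X_n=e^f(1+\hbar g)+o(\hbar)$ uniformly. Then, on $\mathrm{Pol}_n^q$,*
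$$\det(PX_nP)=e^{n\mu(\operatorname{tr}f)+\nu(\operatorname{tr}f)+\mu(\operatorname{tr}g)+\mathcal W(f)}\Big(\det\big(\mathsf T(e^f)e^{-\mathsf T(f)}\big)+o(1)\Big),$$
*where*
$$\mathcal W(f)=\int_0^1\!\int_S\operatorname{tr}\big(e^{-\tau f}(\partial e^{\tau f})\,\bar\partial f\big)\,dA\,d\tau.$$

For scalar $f$ we have $\mathcal W(f)=\frac12\int_S\partial f\,\bar\partial f\,dA$, and the operator determinant equals $\exp(\frac12\sum_{k\ge1}kf_kf_{-k})$ [E2].

### 1.7. Organization of the paper

Section 2 contains weighted estimates and the Toeplitz calculus. The factorization is constructed in Section 3. In Section 4 we analyze the states along $\Gamma$ and prove Theorem 1.6.1. The last step there uses Theorem 1.6.3, which is proved in Section 5. The growth of the edge term is studied in Section 6.

### 1.8. Remarks on other related work

Haimi and Hedenmalm [HH] studied the ensembles for $Q=|z|^2$, and Haimi [Ha] obtained bulk asymptotics for general $Q$. Haimi and Wennman [HaW] proved a central limit theorem including the edge for $Q=|z|^2$. They observed that their method is tied to that weight, and that the method available for $q=1$ does not seem to extend. For $q=1$, the coefficient of $\log n$ can change when $\rho$ vanishes in the droplet [By]. Theorem 1.6.2 involves no such degeneracy.

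For real scalar $f$, Theorem 1.6.3 amounts to the fluctuation theorem of [RV], [AHM]. Its analogue on the circle is Widom's theorem [W]. In Section 4 we use two techniques from Hedenmalm's work on planar orthogonal polynomials [He]: a Cauchy potential made of an error function and a Gaussian, and division along $\Gamma$.

## 2. Preliminaries

### 2.1. A growth bound and a reduction

Let $|\phi|_+$ equal $|\phi|$ off $S$ and $1$ on $S$. The sub-mean value inequality on disks of radius $n^{-1/2}$ centered in $S$, followed by the maximum principle outside $S$, gives the usual Bernstein–Walsh bound
$$|p|^2\le Cn\|p\|^2e^{n\check Q}|\phi|_+^{2j},\qquad p\in\mathrm{Pol}_{n+j}.\tag{2.1.1}$$
With $x=\log|\phi|^2$, our assumptions imply
$$Q-\check Q\ge c\min(x,x^2)\quad\text{off }S.\tag{2.1.2}$$

We now modify $Q$ away from $S$. Take a small $x_0>0$ and a smooth cut-off $\chi_0$ that equals $1$ on $S\cup\{x\le2x_0\}$ and vanishes for $x\ge3x_0$. Take a smooth function $\vartheta_0$ that vanishes for $x\le x_0$, has $\vartheta_0''>0$ for $x>x_0$, and has $\vartheta_0'=e^x/(1+e^x)$ for $x\ge1$. For a large integer $K$, the potential
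$$\chi_0Q+K\vartheta_0(x)$$
is smooth and strictly subharmonic on $\mathbb C$, equals $Q$ near $S$, and exceeds $\check Q$ off $S$. It defines a smooth metric of positive curvature on the line bundle $\mathcal O(K)$ over the sphere.

By (2.1.1)–(2.1.2), passing to this potential changes $\|\sum_s\bar z^sf_s\|^2$ by $O(e^{-cn})\sum_s\|f_s\|^2$ for $f_s\in\mathrm{Pol}_n$. For the new potential we prove in Subsection 3.2 that
$$\Big\|\sum_s\bar z^sf_s\Big\|^2\ge c\,n^{1-q}\sum_s\|f_s\|^2.$$
Hence $Z_{n,q}$ changes by a factor $1+o(1)$. Likewise, the operator $PX_nP$ in Theorem 1.6.3 changes by $O(e^{-cn})$, even if we also alter $f,g$ away from $S$ to make them smooth on the sphere. The proof of that theorem allows such an error.

From now on $Q$ is the modified potential. We let $\mathcal H=\mathrm{Pol}_{Kn-1}$ be the space of entire functions of finite norm, and $\Pi$ the orthogonal projection onto it.

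### 2.2. Hörmander's estimate and decay inside the droplet

Put $J=\lceil\log^2n\rceil$ and $\delta(z)=\min(1,\operatorname{dist}(z,\Gamma))$. Let $\eta$ be the positive part of a smooth defining function of $\Gamma$ that is positive inside. For a small fixed $\varepsilon>0$, the function
$$w=\varepsilon\big(\sqrt{1+n\eta^2}-1\big)$$
is of class $C^{1,1}$ and vanishes off $S$. On $S$ it satisfies
$$w\ge c\sqrt n\,\delta-1,\qquad|\bar\partial w|\le C\varepsilon\sqrt n,\qquad|\Delta w|\le C\varepsilon n.$$

**Lemma 2.2.1.** *Let $|j|\le J^2$. Let $v$ be locally Lipschitz on $\mathbb C$ and holomorphic off $S$, with $v=O(|z|^{n+j-1})$ at infinity.*

(a) *For $\theta\in\{0,1\}$ there is $p\in\mathrm{Pol}_{n+j}$ such that*
$$\|(v-p)e^{-\theta w/2}\|\le Cn^{-1/2}\|e^{-\theta w/2}\bar\partial v\|.$$

(b) *If $h\in\mathcal H$ is orthogonal to $\mathrm{Pol}_{n+j}$, then*
$$\|he^{w/2}\|\le2\|h\|,\qquad|\langle v,h\rangle|\le C\|e^{-w/2}\bar\partial v\|\,\|h\|.$$

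*Proof.* Let $\vartheta$ be smooth, with $\vartheta(x)=x$ for $x\ge0$ and $\vartheta(x)=0$ for $x\le-1$. Put
$$\varphi=n\check Q+jJ^{-2}\vartheta(J^2\log|\phi|^2)+\theta w,$$
where the middle term is extended by zero to the rest of $S$. On $S$ that term is bounded and has Laplacian $O(J^4)$. So $\Delta\varphi\ge cn$ on $S$, and $\varphi$ is harmonic off $S$. Moreover $e^{-\varphi}$ is comparable to $e^{-nQ-\theta w}$ on $S$, and by (2.1.2) it is at least $ce^{-nQ}$ off $S$.

Hörmander's theorem gives a solution of $\bar\partial y=\bar\partial v$ with
$$\int_{\mathbb C}|y|^2e^{-\varphi}dA\le\int_S|\bar\partial v|^2\frac{e^{-\varphi}}{\Delta\varphi}\,dA.$$
As $y$ is holomorphic off $S$, this forces $y=O(|z|^{n+j-2})$. Then $p=v-y$ proves (a), with $C$ independent of small $\varepsilon$.

For (b) we use a weighted absorption argument of the type found in [BC]. Applying (a) with $\theta=1$ to $(e^w-1)h$, we get
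$$\|he^{w/2}\|^2-\|h\|^2=\langle(e^w-1)h-p,h\rangle\le C\varepsilon\|he^{w/2}\|^2.$$
We fix $\varepsilon$ with $C\varepsilon\le\frac12$, which gives the first bound. The second follows from (a) and $\langle v,h\rangle=\langle v-p,h\rangle$. ∎

### 2.3. Toeplitz operators and the star product

For $f$ smooth on the sphere, let $T_f=\Pi f|_{\mathcal H}$. The space $\mathcal H$ is the space of holomorphic sections of $\mathcal O(K)^n$ twisted by the canonical bundle. By [MM, Theorems 7.4.1 and 7.4.2], we have $\|T_f\|\to\sup|f|$, and there are bidifferential operators $C_k$, with $C_0(f,g)=fg$, such that for every $N$
$$T_fT_g=\sum_{k<N}\hbar^kT_{C_k(f,g)}+O(\hbar^N)\tag{2.3.1}$$
in operator norm. Consequently $f\star g=\sum_k\hbar^kC_k(f,g)$ is an associative product on formal power series in $\hbar$, with unit $1$, and $\overline{f\star g}=\bar g\star\bar f$. Being local, it is defined on every open set.

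Put $u=1/\Delta Q$. The next lemma is an instance of Karabegov's separation of variables [K].

**Lemma 2.3.1.** *For $k\ge1$, the operator $C_k(f,\cdot)$ involves only $\bar\partial$, has order at most $k$, and has no term of order zero. Its coefficients are real-analytic wherever $f$ and $Q$ are. Moreover,*
$$C_1(f,g)=-u\,\partial f\,\bar\partial g,\qquad C_2(z,\bar z)=\tfrac12|\partial u|^2.$$

*Proof.* The functions $\partial Q$ and $z\partial Q$ are smooth on the sphere. Integration by parts gives $T_{\partial Q}p=\hbar p'$ and $T_{z\partial Q}p=\hbar(zp)'$. A second integration by parts gives
$$g\star\partial Q=\mathcal Rg,\qquad g\star(z\partial Q)=z\mathcal Rg,\qquad\text{where }\mathcal R=\partial Q-\hbar\partial.$$
By associativity, $\mathcal L=f\star\cdot$ commutes with $\mathcal R$ and $z\mathcal R$. Hence $[\mathcal L,z]\mathcal R=0$. Since $\partial Q\ne0$ on a dense set, inspection of the lowest power of $\hbar$ shows that $[\mathcal L,z]=0$.

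Thus $A_k=C_k(f,\cdot)$ is a polynomial in $\mathfrak d=u\bar\partial$, with coefficients written on the left. We have $A_0=f$ and
$$[A_k,\partial Q]=[A_{k-1},\partial],\qquad A_k1=0\qquad(k\ge1).$$
Because $[\mathfrak d,\partial Q]=1$, the commutator $[A_k,\partial Q]$ is the formal derivative of $A_k$ with respect to $\mathfrak d$. These relations therefore determine $A_k$, and the general assertions follow by induction. In particular $A_1=-(\partial f)\mathfrak d$, and for $f=z$ we get $A_2=\frac12u^{-1}(\partial u)\mathfrak d^2$. ∎

It follows that $f\star g=fg$ whenever $g$ or $\bar f$ is holomorphic.

## 3. Presentation of the factorization

### 3.1. The recursion

We work with formal Laurent series in $\hbar$ whose coefficients are real-analytic in a fixed neighborhood of $S$. Inverses and commutators of such series refer to $\star$.

**Proposition 3.1.1.** *There are real series $D_r$ and a unipotent matrix $L$ of power series such that*
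$$\sum_k\bar L_{kr}\star D_k\star L_{ks}=z^r\bar z^s.\tag{3.1.1}$$
*They have the following form.*

(a) *$D_r=r!\,\hbar^rW_r$, where $W_r=e^{-r\ell}(1+\hbar\omega_r+O(\hbar^2))$ and*
$$\rho\,\omega_r=-\tfrac14r(r-1)\Delta\ell-\tfrac14r(r+1)|\partial\ell|^2.$$

(b) *$L_{rs}=\lambda_r(\bar z^s)$, where $\lambda_r=\sum_{k\ge0}\hbar^k\lambda_{r,k}$. Here $\lambda_{r,k}$ is a differential operator in $\bar\partial$ alone, of order at most $r+k$, and $\lambda_{r,0}=\bar\partial^r/r!$.*

*Proof.* Starting from $D_0=1$ and $c_0=0$, define
$$b_r=D_r^{-1}\star\bar z\star D_r,\qquad c_{r+1}=c_r+[b_r,z],\qquad D_{r+1}=D_r\star c_{r+1}.\tag{3.1.2}$$
This is a form of the nonabelian Toda recursion (compare [EGR]).

Suppose that $D_r$ has leading term $r!\hbar^ru^r$. Then it is invertible, and Lemma 2.3.1 gives $b_r=\bar z+\hbar r\partial u+O(\hbar^2)$. Hence
$$[b_r,z]=\hbar u+\hbar^2\big(ru\Delta u-\tfrac12|\partial u|^2\big)+O(\hbar^3).$$
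By induction the recursion is well defined, and for $r\ge1$,
$$c_r=r\hbar u\Big(1+\hbar\Big(\frac{r-1}2\Delta u-\frac{|\partial u|^2}{2u}\Big)+O(\hbar^2)\Big).$$
Including the term $C_1$ in $D_{r-1}\star c_r$, we obtain
$$\omega_r=\omega_{r-1}+\frac{r-1}2\Delta u-\Big(r-\frac12\Big)\frac{|\partial u|^2}u.$$
So $\omega_r=\frac14r(r-1)\Delta u-\frac12r^2|\partial u|^2/u$. Since $u=e^{-\ell}$, this is (a). The series $D_r$ are real by induction, because
$$D_{r+1}=D_r\star D_{r-1}^{-1}\star D_r+\bar z\star D_r\star z-D_r\star z\star D_r^{-1}\star\bar z\star D_r,$$
with the first term absent for $r=0$.

On finitely supported sequences $x=(x_r)_{r\ge0}$ of series, with $x_{-1}=0$, put
$$(\mathbf Ax)_r=z\star x_r+c_{r+1}\star x_{r+1},\qquad(\mathbf Bx)_r=x_{r-1}+b_r\star x_r.$$
These operators are adjoint to each other for the Hermitian form $(x,y)=\sum_r\bar y_r\star D_r\star x_r$. They commute, by (3.1.2) and the identity $c_{r+1}\star b_{r+1}=b_r\star c_{r+1}$.

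Let $\mathbf e=(1,0,0,\dots)$, so that $\mathbf A\mathbf e=\mathbf e\star z$. Define $L_{rs}=(\mathbf B^s\mathbf e)_r$. Then $L$ is unipotent, $L_{0s}=\bar z^s$, and
$$(\mathbf B^s\mathbf e,\mathbf B^r\mathbf e)=(\mathbf B^s\mathbf A^r\mathbf e,\mathbf e)=\bar z^s\star z^r=z^r\bar z^s.$$
This is (3.1.1).

Finally, the relation $\mathbf A\mathbf B^s\mathbf e=(\mathbf B^s\mathbf e)\star z$ reads $L_{r+1,s}=c_{r+1}^{-1}\star[L_{rs},z]$. We may therefore take
$$\lambda_0f=f,\qquad\lambda_{r+1}f=c_{r+1}^{-1}\star\big(z\,\lambda_rf-z\star\lambda_rf\big).$$
Assertion (b) follows from Lemma 2.3.1 by induction. ∎

### 3.2. From symbols to determinants

Truncate $L$ and $W=\operatorname{diag}(W_r)_{r<q}$ modulo $\hbar^{q+1}$. Extend their coefficients smoothly from a neighborhood of $S$ to the sphere, keeping $L$ unipotent and $W$ real diagonal with positive leading coefficient. Put
$$\Sigma=\operatorname{diag}\big(\sqrt{r!\,\hbar^r}\big),\qquad\tilde L=\Sigma L\Sigma^{-1},\qquad\mathbf L=T_{\tilde L},\qquad\mathbf W=T_W.$$
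For $f\in\mathrm{Pol}_n^q$, the relations (2.3.1), (3.1.1) and (2.1.1) give
$$\Big\|\sum_s\bar z^sf_s\Big\|^2=\langle\mathbf W\Sigma T_Lf,\Sigma T_Lf\rangle+O(\hbar^{q+1})\|f\|^2.$$
We have $c\le\mathbf W\le C$, and $T_L^{-1}$ is uniformly bounded because $T_L$ is bounded and unipotent. So the main term is at least $c\hbar^{q-1}\|f\|^2$. This proves the lower bound used in Subsection 2.1.

The relative error is thus $O(\hbar^2)$, on a space of dimension $qn$. Since $\Sigma T_L=\mathbf L\Sigma$, we conclude that
$$\frac{Z_{n,q}}{Z_{n,1}^q}=(1+o(1))\,\det(P\mathbf L^*\mathbf W\mathbf LP)\prod_{r<q}(r!\,\hbar^r)^n.\tag{3.2.1}$$

## 4. Analysis along the edge

### 4.1. Edge states

Let $\mathcal Q$ be bounded and holomorphic off $S$, with $\operatorname{Re}\mathcal Q=Q$ on $\Gamma$. The functions
$$E=\phi^ne^{n\mathcal Q/2},\qquad F=\big(\phi'\cdot\gamma\circ\phi\big)^{1/2}$$
extend holomorphically and without zeros across $\Gamma$. Define $R$ by $|E|^2e^{-nQ}=e^{-nR}$, so that $R=Q-\check Q$ off $S$.

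The function $R$ vanishes to second order on $\Gamma$, and $\Delta R=\rho$ nearby. Hence $R=t^2/2$ in a collar around $\Gamma$, where $t$ is real-analytic and positive outside $S$. On $\Gamma$ we have $|\partial t|^2=\rho$, and the outward unit normal is $\phi|\phi'|/\phi'$. Therefore
$$\bar\partial t=|F|^2\phi/\phi'\quad\text{on }\Gamma.\tag{4.1.1}$$

Let $\chi$ be a smooth cut-off supported in the collar and equal to $1$ near $\Gamma$. Let $\chi_+$ equal $\chi$ on $S$ and $1$ off $S$. For $|j|<J^2$, put
$$v_j=(n/2\pi)^{1/4}\chi EF\phi^j.$$
Changing $\chi$ changes $v_j$ by $O(e^{-cn})$, so we may shrink the collar whenever needed.

In the coordinates $(t,\arg\phi)$ we have $|F|^2dA=(1+O(t))\,dt\,d\sigma$. Let $\mathfrak m_m$ be the $m$th moment of the standard normal law. For smooth $f$, rescaling $t$ gives
$$\big\langle(\sqrt n\,t)^mfv_j,v_i\big\rangle=\mathfrak m_m\int_{\mathbb T}f\zeta^{j-i}d\sigma+\tilde O(n^{-1/2}).\tag{4.1.2}$$

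The next lemma is a version of the leading order asymptotics of [HW], written in terms of the single curve $\Gamma$. Its proof uses the error function ansatz of [He].

**Lemma 4.1.1.** *For $|j|<J^2$ there is $p_j\in\mathrm{Pol}_{n+j+1}$ with $p_j\equiv v_j$. The orthonormal polynomial $e_j$ of degree $n+j$, with a suitable unimodular factor, satisfies $\|e_j-v_j\|=\tilde O(n^{-1/2})$.*

*Proof.* To obtain $p_j$, replace $\chi$ by $\chi_+$ in $v_j$ and apply Lemma 2.2.1(a) with $\theta=0$. By (4.1.2), $\|p_j\|=1+\tilde O(n^{-1/2})$. It remains to show that $\langle p,v_j\rangle=\tilde O(n^{-1})$ uniformly for unit vectors $p\in\mathrm{Pol}_{n+j}$.

Put $A=\phi'/(F\phi^{j+1})$. By (4.1.1), the function $\bar F\bar\phi^j-A\bar\partial t$ vanishes on $\Gamma$. Division by $\bar\partial R=t\,\bar\partial t$ gives
$$\bar F\bar\phi^j=A\,\bar\partial t+B\,\bar\partial R,\qquad|B|+|\bar\partial B|\le CJ^4e^{CJ^2|t|}.$$
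Let $\Phi$ be the standard normal distribution function. Integrating by parts in both terms, we find
$$\Big(\frac{2\pi}n\Big)^{1/4}\langle p,v_j\rangle=-\sqrt{\frac{2\pi}n}\int\frac{pA}E\,\Phi(\sqrt n\,t)\,\bar\partial\chi\,dA+\hbar\int\frac pE\,\bar\partial(\chi B)\,e^{-nR}dA.$$
The last term is $\tilde O(n^{-5/4})$ by the Cauchy–Schwarz inequality.

In the first integral we replace $\Phi(\sqrt n\,t)$ by $1_{\mathbb C\setminus S}$. The two differ by at most $e^{-nR}$, so the error is negligible by (2.1.1). What remains is a multiple of $\int_\Gamma(pA/E)\,dz$. This integral vanishes, since $pA/E$ is holomorphic off $S$ and is $O(|z|^{-2})$ at infinity. ∎

Define $I,I_0:L^2(\mathbb T)\to\mathcal H$ by
$$I\zeta^j=p_j,\qquad I_0\zeta^j=e_j\qquad(|j|<J^2),$$
and by zero on the other frequencies. Then $I_0$ is a partial isometry, and $\|I-I_0\|=\tilde O(n^{-1/2})$. Both operators map $H_-$ into $\mathrm{Pol}_n^q$.

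### 4.2. Toeplitz operators almost preserve the degree

The entries of $\mathbf L$ contain positive powers of $n$. For this reason we need the following estimate to all orders.

**Lemma 4.2.1.** *Let $f$ be bounded on $\mathbb C$ and real-analytic near $\Gamma$. Uniformly for $|j|\le J^2/2$ and for unit vectors $p\in\mathrm{Pol}_{n+j}$ and $h\in\mathcal H\ominus\mathrm{Pol}_{n+j+J}$, the number $\langle fp,h\rangle$ is negligible.*

*Proof.* On the union of the collar and $\mathbb C\setminus S$, put $p^{[i]}=E\,\hbar^i\partial^i(p/E)$. By (2.1.1),
$$|p/E|\le C\sqrt n\,e^{n1_SR/2}|\phi|_+^j.$$
On the disk of radius $(\sqrt n+n\delta(z))^{-1}$ about $z$, this majorant varies by a bounded factor. Cauchy's estimate therefore gives
$$|p^{[i]}|\le C_i\,n^{(1-i)/2}(1+\sqrt n\,\delta)^i\,e^{n\check Q/2}|\phi|_+^j.\tag{4.2.1}$$

Write $\mathcal M_i(g)=\langle\chi gp^{[i]},h\rangle$. Combining (4.2.1) with (2.1.2) and the bound $\|he^{w/2}\|\le2$, we get
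$$|\mathcal M_i(g)|\le C_i\,n^{(1-i)/2}\sup_{\operatorname{supp}\chi}|g|,\qquad\langle fp,h\rangle\equiv\mathcal M_0(f).\tag{4.2.2}$$

We claim that $\mathcal M_i(A)\equiv0$ if $A$ is holomorphic near $\Gamma$. Expand $A$ in a Laurent series in $\phi$, and let $A^\flat$ be the part with exponents at most $J$. On a thin collar, $A-A^\flat=O(e^{-cJ})$, which is negligible. The function $v=\chi_+A^\flat p^{[i]}$ is holomorphic off $S$ and is $O(|z|^{n+j+J-1})$ at infinity. Since $|A^\flat|\le C|\phi|_+^J$, the estimates (4.2.1) and (2.1.2) show that $\mathcal M_i(A)\equiv\langle v,h\rangle$. On the support of $\bar\partial v$ we have $w\ge c\sqrt n$. So $\langle v,h\rangle\equiv0$ by Lemma 2.2.1(b), which proves the claim.

Now let $g$ be real-analytic near $\Gamma$. Let $A$ be the holomorphic extension of $g|_\Gamma$. Then $g=A+B\,\partial R$ with $B$ real-analytic near $\Gamma$. Using $(\partial R)e^{-nR}=-\hbar\,\partial e^{-nR}$ and integrating by parts, we obtain
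$$\mathcal M_i(g)\equiv\hbar\,\mathcal M_i(\partial B)+\mathcal M_{i+1}(B).$$
The term containing $\partial\chi$ is negligible, for the same reason as in (4.2.2).

Apply this relation $N$ times, on a collar chosen in terms of $f$ and $N$. Up to a negligible error, $\mathcal M_0(f)$ becomes a finite sum of terms $\hbar^{N-i}\mathcal M_i(g)$, with $0\le i\le N$ and $g$ independent of $n$. By (4.2.2), each is $O(n^{(1-N)/2})$. As $N$ is arbitrary, the lemma follows. ∎

**Proposition 4.2.2.** *Let $f$ be real-analytic near $\Gamma$, and let $m\ge0$. Uniformly for $|j|\le J^2/4$,*
$$\Pi\big((\sqrt n\,t)^mfv_j\big)=\mathfrak m_m\,I(f\zeta^j)+\tilde O(n^{-1/2}).$$
*In particular, if $f$ is also smooth on the sphere, then $T_fI\zeta^j=I(f\zeta^j)+\tilde O(n^{-1/2})$.*

*Proof.* Put $g=\chi(\sqrt n\,t)^mf$. Both $v_j$ and $e_j$ have negligible norm outside $\{\delta\le Jn^{-1/2}\}$. For $e_j$ this follows from (2.1.1) off $S$ and from Lemma 2.2.1(b) on $S$. Within this band, $g=\tilde O(1)$. Hence $gv_j=ge_j+\tilde O(n^{-1/2})$, and both vectors have norm $\tilde O(1)$.

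Lemma 4.2.1, applied to $\chi t^mf$ and to its conjugate, gives
$$\Pi(ge_j)\equiv\sum_{|i-j|\le J}\langle ge_j,e_i\rangle e_i.$$
By Lemma 4.1.1, the coefficients are given by (4.1.2). The Fourier coefficients of $f$ of index larger than $J$ in absolute value have negligible sum, and the assertion follows. ∎

### 4.3. The action of $\mathbf L$ on edge states

Write $\bar z-\mathcal S=\xi t$ in the collar, with $\xi$ real-analytic. On $\Gamma$ we have $\xi=1/\bar\partial t$, so (4.1.1) gives
$$\xi^2=\frac{\overline{\zeta\psi'}}{|\gamma|^2\,\zeta\psi'}\quad\text{on }\mathbb T.$$
Let $\beta$ be the holomorphic extension of $\xi^2|_\Gamma$, and put
$$M=\exp\big(\sqrt n\,\mathcal S\mathcal N+\tfrac12\beta\mathcal N^2\big),\qquad G=\operatorname{diag}(\gamma^{-r}).$$
Since $G\mathcal NG^{-1}=\gamma\mathcal N$, on $\mathbb T$ we have
$$\Lambda_n=GMG^{-1},\qquad W=G^*G+O(\hbar).\tag{4.3.1}$$

**Lemma 4.3.1.** *There is an operator $\tilde I:L^2(\mathbb T;\mathbb C^q)\to\mathcal H^q$ with $\|\tilde I-I\|=\tilde O(n^{-1/2})$ such that*
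$$\mathbf LIx\equiv\tilde I(Mx)$$
*uniformly for trigonometric polynomials $x$ of norm one and degree $O(J)$.*

*Proof.* For a scalar $a$, the matrix with entries $\binom sra^{s-r}$ is $\Sigma^{-1}e^{\sqrt n\,a\mathcal N}\Sigma$. The truncated operators $\lambda_r$ commute with multiplication by holomorphic functions. Hence, in the collar,
$$\big(\tilde Le^{-\sqrt n\,\mathcal S\mathcal N}\big)_{rs}=\sqrt{r!/s!}\;n^{(s-r)/2}\,\lambda_r\big((\bar z-\mathcal S)^s\big).$$
This matrix is unipotent. For $s>r$, Proposition 3.1.1(b) shows that the term $k=0$ of $\lambda_r((\bar z-\mathcal S)^s)$ is $\binom sr(\xi t)^{s-r}$. The term of index $k\ge1$ is $O(\hbar^k|t|^{\max(s-r-k,0)})$. It follows that
$$\tilde LM^{-1}=e^{\sqrt n\,t\xi\mathcal N}e^{-\beta\mathcal N^2/2}+O\big(n^{-1/2}(1+\sqrt n|t|)^q\big).\tag{4.3.2}$$

For $y\in\mathbb C^q$ and $|j|\le J^2/4$, define $\tilde I(\zeta^jy)=\Pi(\tilde LM^{-1}v_jy)$. On the other frequencies put $\tilde I=I$. The main term of (4.3.2) is a polynomial in $\sqrt n\,t$ with real-analytic coefficients, and
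$$\sum_m\mathfrak m_m\frac{(\xi\mathcal N)^m}{m!}=e^{\beta\mathcal N^2/2}\quad\text{on }\Gamma.$$
So Proposition 4.2.2 gives $\|\tilde I-I\|=\tilde O(n^{-1/2})$.

Write $M=\sum_lM_l\phi^l$. On a thin collar the sum over $|l|>J$ is uniformly negligible. As $\phi^lv_j=v_{j+l}$, for $j=O(J)$ we get
$$\mathbf LI(\zeta^jy)\equiv\Pi\big(\tilde LM^{-1}\cdot Mv_jy\big)\equiv\sum_{|l|\le J}\tilde I(\zeta^{j+l}M_ly)\equiv\tilde I(M\zeta^jy).\qquad∎$$

The order of the factors in this lemma matters. The error $\tilde I-I$ acts after the large matrix $M$, so it is a small *relative* error.

### 4.4. Extraction of the edge determinant

**Proposition 4.4.1.** *We have*
$$\det(P\mathbf L^*\mathbf W\mathbf LP)=(1+o(1))\,\mathcal A(\Lambda_n)\det(P\mathbf WP).$$

*Proof.* Call an operator on $L^2(\mathbb T;\mathbb C^q)$ *short-range* if its Fourier matrix is bounded by $n^Ce^{-c|i-j|}$. Sums and products of such operators are short-range. This class contains $\mathsf P$, $M$, $G^{\pm1}$ and $G^*$. It also contains $\mathsf T(\Lambda_n)^{-1}$, which is a finite Neumann series, and hence $Y=\mathsf H(\Lambda_n)\mathsf T(\Lambda_n)^{-1}$. Up to negligible errors, a short-range operator takes trigonometric polynomials of degree $O(J)$ to trigonometric polynomials of degree $O(J)$. The preceding results therefore apply to all vectors below.

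Let $\mathcal P=\mathrm{Pol}_{n-qJ}^q$, and let $\mathcal E\subset H_-$ be spanned by the frequencies $-qJ,\dots,-1$. Define two maps from $\mathcal P\oplus\mathcal E$ to $\mathrm{Pol}_n^q$:
$$\Psi_0(p,x)=p+IG^{-1}x,\qquad\Psi_1(p,x)=P\mathbf L^{-1}p+IG^{-1}\mathsf T(\Lambda_n)^{-1}x.$$
With respect to the $q$ components, both maps are block upper triangular, and they have the same $n\times n$ diagonal blocks. Their determinants are thus equal. So it suffices to compare the Gram determinants of $\mathbf L\Psi_1$ and $\Psi_0$ for the inner product $\langle\mathbf W\cdot,\cdot\rangle$.

The entries of $\mathbf L^{-1}$ are sums of products of at most $q-1$ Toeplitz operators, multiplied by powers of $n$. By Lemma 4.2.1, $P\mathbf L^{-1}\equiv\mathbf L^{-1}$ on $\mathcal P$. Together with Lemma 4.3.1 and (4.3.1), this gives, uniformly on unit vectors,
$$\mathbf L\Psi_1(p,x)\equiv p+\tilde IG^{-1}(x+Yx).\tag{4.4.1}$$

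Let $y$ be a trigonometric polynomial of degree $O(J)$ with no frequency below $-qJ$. By Proposition 4.2.2 and (4.3.1),
$$\mathbf WIG^{-1}y=I_0G^*y+\tilde O(n^{-1/2})\|y\|.$$
The function $G^*y$ has no frequency below $-qJ$ either, so $I_0G^*y\perp\mathcal P$. Also $\langle G^*y,G^{-1}y\rangle_{L^2(\mathbb T)}=\|y\|^2$. Hence, writing $\|\cdot\|_{\mathbf W}$ for the norm defined by $\mathbf W$,
$$\|p+IG^{-1}y\|_{\mathbf W}^2=\|p\|_{\mathbf W}^2+\|y\|^2+\tilde O(n^{-1/2})\|y\|\big(\|p\|+\|y\|\big).\tag{4.4.2}$$
The same holds with $\tilde I$ in place of $I$.

In particular, the map on the right of (4.4.1) is uniformly bounded below. The negligible error there changes its Gram determinant only by a factor $1+o(1)$. Furthermore, the squared $\mathbf W$-distance from $IG^{-1}y$ or $\tilde IG^{-1}y$ to $\mathcal P$ is $(1+\tilde O(n^{-1/2}))\|y\|^2$.

We now take Schur complements with respect to $\mathcal P$. Let $\mathcal G$ be the determinant of the compression of $\mathbf W$ to $\mathcal P$. Since $\dim\mathcal E=O(J)$, the Gram determinants of $\Psi_0$ and $\mathbf L\Psi_1$ are
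$$(1+o(1))\,\mathcal G\qquad\text{and}\qquad(1+o(1))\,\mathcal G\,\det\nolimits_{\mathcal E}(1+Y^*Y),$$
where $\det_{\mathcal E}$ is the determinant of the compression to $\mathcal E$.

Finally, $Y$ maps negative frequencies to nonnegative ones, so $|Y_{ij}|\le n^Ce^{-c(|i|+|j|)}$. Compression to $\mathcal E$ therefore changes $Y^*Y$ negligibly in trace norm. On positive operators, $\log\det(1+\cdot)$ is $1$-Lipschitz for that norm. Hence $\det_{\mathcal E}(1+Y^*Y)=(1+o(1))\mathcal A(\Lambda_n)$. ∎

### 4.5. The proof of the main theorem

*Proof of Theorem 1.6.1.* By (3.2.1) and Proposition 4.4.1, it remains to evaluate $\det(P\mathbf WP)=\prod_r\det(PW_rP)$. Put
$$\mathcal V=\int_{\mathbb C}|\partial\ell^S|^2dA=\int_S|\partial\ell|^2dA+\sum_{k\ge1}k|\ell_k|^2,$$
so that $\nu(\ell)=\frac12\int_S\Delta\ell\,dA-\frac12\mathcal V$. The scalar case of Theorem 1.6.3 and Proposition 3.1.1(a) give
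$$\begin{aligned}\log\det(PW_rP)&=-rn\mu(\ell)-r\nu(\ell)+\tfrac12r^2\mathcal V+\mu(\omega_r)+o(1)\\&=-rn\mu(\ell)+\binom{r+1}2\mathcal C_Q+o(1).\end{aligned}$$
Summing over $r<q$, and using $\sum_{r<q}\binom{r+1}2=\binom{q+1}3$, completes the proof. ∎

## 5. The Szegő–Widom theorem on a droplet

### 5.1. Products of compressions

**Lemma 5.1.1.** *Let $f,g$ be smooth on the sphere. Then*
$$\big\|Pg(1-P)fP-\hbar P(u\,\partial g\,\bar\partial f)P-I_0\,\mathsf Pg(1-\mathsf P)f\mathsf P\,I_0^*\big\|_1\to0.$$
*Each of the three operators has trace norm at most $C\|f\|_{C^1}\|g\|_{C^1}$, with the $C^1$ norms taken on the sphere.*

*Proof.* Suppose first that $f,g$ are real-analytic near $\Gamma$. Split $1-P=(1-\Pi)+(\Pi-P)$. By (2.3.1) and Lemma 2.3.1,
$$Pg(1-\Pi)fP=\hbar P(u\,\partial g\,\bar\partial f)P+O(\hbar^2).$$
The error has rank at most $n$, so its trace norm is $O(\hbar)$.

By Lemma 4.2.1, $(\Pi-P)fP$ is negligible on $\mathrm{Pol}_{n-J}$. On the remaining vectors $e_{-J},\dots,e_{-1}$ we use Proposition 4.2.2. This gives
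$$\big\|(\Pi-P)fP-I_0(1-\mathsf P)f\mathsf PI_0^*\big\|_2\to0.$$
Multiplying by the adjoint of the same relation for $\bar g$ proves the limit for such $f,g$.

Let $x_1,x_2,x_3$ be the Cartesian coordinates on the sphere. By the case just proved,
$$\|[P,x_i]\|_2^2=2\operatorname{tr}Px_i(1-P)x_iP=O(1).$$
The kernel of $[P,f]$ is the kernel of $P$ times a difference of two values of $f$. Hence
$$\|[P,f]\|_2^2\le C\|f\|_{C^1}^2\sum_i\|[P,x_i]\|_2^2\le C\|f\|_{C^1}^2.$$
This bounds the first operator. The second has rank at most $n$ and norm at most $C\hbar\|f\|_{C^1}\|g\|_{C^1}$. The third is bounded by the Hilbert–Schmidt estimate for Hankel operators with $C^1$ symbols. The general case follows by approximating $f,g$ in $C^1$ by polynomials in the $x_i$. ∎

### 5.2. Comparison with an exponential

We use the theorem of Ameur, Hedenmalm and Makarov [AHM] on the mean of linear statistics. Under (i)–(ii) it states that, for bounded smooth scalar $h$,
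$$\operatorname{tr}(PhP)=n\mu(h)+\nu(h)+o(1).\tag{5.2.1}$$
As in Ehrhardt's treatment of the circle [E1], we compare $Pe^fP$ with $e^{PfP}$.

*Proof of Theorem 1.6.3.* Differentiation in $\tau$ gives the following identity on $\mathrm{Pol}_n^q$:
$$Pe^fP\,e^{-PfP}=1+\int_0^1Pe^{\tau f}(1-P)fP\,e^{-\tau PfP}d\tau.\tag{5.2.2}$$
The same identity holds on $H_-$ with $\mathsf P$ in place of $P$. In particular, $\mathsf K=\mathsf T(e^f)e^{-\mathsf T(f)}-1$ is of trace class.

By Proposition 4.2.2 and uniform approximation of $f$,
$$Pf^*PI_0x-I_0\mathsf T(f^*)x\to0\qquad\text{for every }x\in H_-.$$
This passes to powers and to exponentials. Approximating by operators of finite rank, we find that for every trace class operator $\mathsf B$ on $H_-$,
$$\big\|I_0\mathsf BI_0^*e^{-\tau PfP}-I_0\mathsf Be^{-\tau\mathsf T(f)}I_0^*\big\|_1\to0.$$
Insert Lemma 5.1.1 in (5.2.2), entry by entry, and use dominated convergence. Up to an operator of trace norm $o(1)$, we obtain
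$$PX_nP\,e^{-PfP}=1+B_n+I_0\mathsf KI_0^*,$$
where
$$B_n=\hbar\int_0^1P\big(u(\partial e^{\tau f})\bar\partial f\big)P\,e^{-\tau PfP}d\tau+\hbar\,Pe^fgP\,e^{-PfP}.$$

We have $\|B_n\|=O(\hbar)$ and $\|B_n\|_1=O(1)$. Thus $\|B_nI_0\mathsf KI_0^*\|_1\to0$ and $\det(1+B_n)=e^{\operatorname{tr}B_n+o(1)}$. Continuity of the determinant in trace norm yields
$$\det(PX_nP)\,e^{-\operatorname{tr}PfP}=e^{\operatorname{tr}B_n}\det(1+\mathsf K)+o(1).$$

It remains to find the limit of $\operatorname{tr}B_n$. Apply (5.2.2) to $-\tau f$ and use the bounds in Lemma 5.1.1. For smooth matrix functions $h$, this shows that $PhP\,e^{-\tau PfP}-Phe^{-\tau f}P$ has bounded trace norm. By (5.2.1),
$$\hbar\operatorname{tr}\big(PhP\,e^{-\tau PfP}\big)\to\mu\big(\operatorname{tr}(he^{-\tau f})\big).$$
Since $u\,d\mu=1_S\,dA$, we get $\operatorname{tr}B_n\to\mathcal W(f)+\mu(\operatorname{tr}g)$. Applying (5.2.1) to $\operatorname{tr}f$ finishes the proof. ∎

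## 6. Growth analysis of the edge determinant

### 6.1. Reduction to two by two matrices

Let $\pi_q$ be the irreducible representation of $SL_2(\mathbb C)$ on $\mathbb C^q$, written in an orthonormal weight basis so that it is unitary on $SU(2)$. Let $\mathsf e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We may arrange that the nonzero entries of $\mathcal N_0=d\pi_q(\mathsf e)$ are positive and fill the superdiagonal. The weights are $q-1-2r$, so
$$\operatorname{tr}\big(d\pi_q(a)\,d\pi_q(b)\big)=\kappa\operatorname{tr}(ab),\qquad\kappa=\frac12\sum_{r<q}(q-1-2r)^2=\binom{q+1}3.\tag{6.1.1}$$
Scaling by this index is familiar for loop groups and their tau functions [PS], [CW]. We give a direct proof of the case we need.

**Lemma 6.1.1.** *For real $\tau$,*
$$\mathcal A\big(e^{\tau\bar\psi\mathcal N_0}\big)=\det(1+\tau^2\mathsf H_\psi^*\mathsf H_\psi)^\kappa.$$

*Proof.* For $q=2$ the only nonzero block of $Y$ is $\tau\mathsf H(\bar\psi)$, whose matrix is the complex conjugate of $\tau\mathsf H_\psi$. The assertion is then immediate.

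In general, put $\Xi=\bar\psi\mathcal N_0$ and $\Omega=e^{\tau\Xi}\,\mathsf T(e^{\tau\Xi})^{-1}=1+Y$. Let $\mathsf P_\tau=\Omega(\Omega^*\Omega)^{-1}\Omega^*$ be the orthogonal projection onto $e^{\tau\Xi}H_-$. It differs from $\mathsf P$ by a trace class operator. With a dot denoting $d/d\tau$, we have
$$\dot\Omega=(1-\Omega\mathsf P)\Xi\Omega,\qquad(\Omega^*\Omega)^{-1}\Omega^*=\mathsf P\mathsf P_\tau.$$
Therefore
$$\frac d{d\tau}\log\det\Omega^*\Omega=2\operatorname{Re}\operatorname{tr}\big(\mathsf P(\mathsf P_\tau-1)\Xi\Omega\big)=2\operatorname{Re}\operatorname{tr}\big((\mathsf P_\tau-\mathsf P-Y\mathsf P)\Xi\big).$$
The operator $Y\mathsf P\Xi$ is strictly block upper triangular, so its trace is zero.

By the Iwasawa decomposition of loops [PS, Theorem 8.1.1], we can write $e^{\tau\bar\psi\mathsf e}=U_0B_0$. Here $U_0$ is a smooth loop in $SU(2)$, and $B_0$ is a smooth loop that extends holomorphically to $\mathbb D_e\cup\{\infty\}$ with values in $SL_2(\mathbb C)$. With $U=\pi_q(U_0)$, we get $\mathsf P_\tau=U\mathsf PU^{-1}$. The operator $\mathsf P_\tau-\mathsf P$ then has the smooth kernel
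$$\big(U(\zeta)U(\zeta')^{-1}-1\big)\frac{\zeta'}{\zeta-\zeta'}$$
with respect to $d\sigma$. Consequently
$$\frac d{d\tau}\log\mathcal A(e^{\tau\Xi})=2\operatorname{Re}\int_{\mathbb T}\operatorname{tr}\Big(\zeta\frac{dU}{d\zeta}U^{-1}\Xi\Big)d\sigma.$$
By (6.1.1), this is $\kappa$ times its value for $q=2$. Integration from $\tau=0$ proves the lemma. ∎

### 6.2. The proof of the growth theorem

*Proof of Theorem 1.6.2.* Put $\Lambda^0=e^{\sqrt n\,\bar\psi\mathcal N_0}$, and let $Y_0$ be its graph operator. Choose a positive diagonal matrix $\mathsf D$ with $\mathcal N=\mathsf D\mathcal N_0\mathsf D^{-1}$. By (4.3.1),
$$\Lambda_nH_-=\Theta\Lambda^0H_-,\qquad\text{where }\Theta=Ge^{\beta\mathcal N^2/2}\mathsf D.$$
The loop $\Theta$ is real-analytic, upper triangular and independent of $n$. The operator $\mathsf T(\Theta)$ is invertible, because its diagonal blocks are.

The map $\Omega=\Theta(1+Y_0)\mathsf T(\Theta)^{-1}$ has range $\Lambda_nH_-$, which is the graph of $Y$. So $\Omega=(1+Y)\mathsf P\Omega$. Moreover $\mathsf P\Omega-1=\mathsf P\Theta Y_0\mathsf T(\Theta)^{-1}$ is nilpotent and of trace class. Hence $\mathcal A(\Lambda_n)=\det\Omega^*\Omega$.

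Write $1+Y_0=V(1+Y_0^*Y_0)^{1/2}$, with $V$ an isometry, and put $\Omega_1=\Theta V\mathsf T(\Theta)^{-1}$. Multiplicativity and similarity invariance of the determinant give
$$\mathcal A(\Lambda_n)=\mathcal A(\Lambda^0)\det\Omega_1^*\Omega_1.$$
We have $c\le\Omega_1^*\Omega_1\le C$. If $s_k$ denotes the $k$th singular value, then $V$ differs from the inclusion of $H_-$ by at most $2\sum_k\min(1,s_k(Y_0))$ in trace norm. When $V$ is replaced by that inclusion, $\Omega_1^*\Omega_1-1$ becomes a fixed trace class operator. Together with Lemma 6.1.1, this shows that
$$\Big|\log\mathcal A(\Lambda_n)-\kappa\sum_k\log\big(1+n\,s_k(\mathsf H_\psi)^2\big)\Big|\le C+C\sum_k\min\big(1,s_k(Y_0)\big).\tag{6.2.1}$$

The exponential decay of the matrix entries gives $s_k(Y_0)\le n^Ce^{-ck}$ and $s_k(\mathsf H_\psi)\le Ce^{-ck}$. So the right side of (6.2.1) is $O(\log n)$, and the sum on the left is $O(\log^2n)$. This proves the first assertion.

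By Kronecker's theorem, $\mathsf H_\psi$ has finite rank $d$ exactly when $\psi$ is rational of degree $d+1$. If the rank is infinite, the sum on the left of (6.2.1) eventually exceeds any fixed multiple of $\log n$. This proves (b).

If $\psi$ is rational, then $Y_0$ is a polynomial in $\sqrt n$ whose coefficients have finite rank. The right side of (6.2.1) is then bounded, so $\mathcal A(\Lambda_n)$ is comparable to $n^{\kappa d}$. Also, $\Omega^*\Omega$ is a fixed invertible operator plus a polynomial in $\sqrt n$ with coefficients of finite rank. Hence $\mathcal A(\Lambda_n)$ is itself a polynomial in $\sqrt n$, and $n^{-\kappa d}\mathcal A(\Lambda_n)$ has a positive limit. This proves (a).

For (c), take a small $a>0$ and
$$\psi(\zeta)=\zeta+a\int_0^{1/2}\frac{dx}{\zeta-x}.$$
This map is univalent near $\overline{\mathbb D}_e$. The quadratic form of $\mathsf H_\psi$, evaluated on the coefficients of a polynomial $p$, is $a\int_0^{1/2}|p|^2dx$. For $p\in\mathrm{Pol}_k$, expansion in Legendre polynomials shows that this is at least $e^{-Ck}\|p\|_{L^2(\mathbb T)}^2$. By the min-max principle, $s_k(\mathsf H_\psi)\ge e^{-Ck}$. Then (6.2.1) gives $\log\mathcal A(\Lambda_n)\ge c\log^2n$ for any potential satisfying (i)–(ii) with droplet $S=\mathbb C\setminus\psi(\mathbb D_e)$.

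It remains to construct such a potential. Let $\rho$ be the constant for which $\mu=\rho1_S\,dA$ has mass one, and put $\check Q(z)=\int\log|z-z'|^2d\mu(z')$. The Cauchy–Kovalevskaya theorem gives a function $R$ near $\Gamma$ with $\Delta R=\rho$ that vanishes on $\Gamma$ together with its gradient. It is positive at nearby points off $\Gamma$. Set $Q=\check Q$ on $S$ and $Q=\check Q+R$ in a thin exterior collar. Near $S$ this function is $C^1$ and satisfies $\Delta Q=\rho$, so it is real-analytic there. Extend it smoothly so that $Q>\check Q$ off $S$ and $Q=|z|^2$ near infinity. Then $\check Q$ is its obstacle function, and (i)–(ii) hold. ∎
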